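\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\overline{B_R}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\mathbf p}
\newcommand{\U}{\mathcal U}

\title[Determining Schr\"odinger operators from the scattering map]{Determining time-dependent Schr\"odinger operators from the scattering map, with conjugate points and trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

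\begin{document}

\begin{abstract}
Consider a Schr\"odinger operator with smooth time-dependent coefficients which is free outside a compact subset of spacetime. We prove that its scattering map determines the metric and the electromagnetic potentials up to gauge. This holds for every non-trapping metric in every dimension $n\ge2$, and for $n\ge3$ also for an open class of metrics with trapped geodesics, stable trapping included. No convexity or analyticity is assumed, and no geometric condition is placed on the second operator. For $D_t+\Delta_{g(t)}+V$ with $V$ real there is no gauge freedom, so $g$ and $V$ are determined exactly.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The scattering map and the main result}

This article asks whether a time-dependent Schr\"odinger operator can be recovered from its scattering map. Let $n\ge2$, $D=-i\partial$, and
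\begin{equation}\label{eq:P}
P=D_t+|g|^{-1/2}\sum_{j,k}(D_{z_j}+A_j)\,|g|^{1/2}g^{jk}\,(D_{z_k}+A_k)+V
\quad\text{on }\R_t\times\R^n_z .
\end{equation}
Here $g(t)$ is a Riemannian metric, $|g|=\det g$, $A$ is real and $V$ is complex. We fix $R,T>0$ and assume that $g-g_0$, $A$ and $V$ belong to $C_c^\infty((-T,T)\times B_R)$, where $g_0$ is the Euclidean metric and $B_R=\{|z|<R\}$. When $A=0$ we have $P=D_t+\Delta_{g(t)}+V$, with the positive Laplacian.

A solution of $Pu=0$ evolves freely for $|t|\ge T$, and so behaves like $(4\pi it)^{-n/2}e^{i|z|^2/4t}u_\pm(z/2t)$ as $t\to\pm\infty$. The \emph{scattering map} is $S:u_-\mapsto u_+$. The profile $u_\pm$ is the Fourier transform of $e^{\pm iT\Delta_{g_0}}u(\pm T)$. Thus $S$ is defined whether or not there is trapping, and knowing $S$ is the same as knowing the propagator $U(T,-T)$.

A \emph{gauge transformation} is an operator
\[
(\mathcal Gu)(t,z)=e^{i\phi(t,z)}u(t,\psi_t(z)),
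\]
where $\psi_t$ is a smooth family of diffeomorphisms of $\R^n$, $\phi$ is smooth and real, and $\psi_t(z)=z$, $\phi=0$ outside $[-T,T]\times\B$. Two operators intertwined by $\mathcal G$ have the same scattering map.

Jia \cite{J1} showed that $S$ determines each $g(t)$ up to isometry if $n\ge3$ and the metrics are non-trapping and admit a strictly convex function. We replace these hypotheses by the following one. Call a geodesic \emph{escaping} if it tends to infinity in both directions.

\begin{definition}\label{def:adm}
A metric on $\R^n$, equal to $g_0$ outside $B_R$, is \emph{admissible} if the following hold for every $z\in\B$ and $\zeta\in T_z^*\R^n\setminus0$.
\begin{enumerate}
\item[(i)] There is an escaping geodesic $\gamma$ with $\gamma(0)=z$ and $\zeta(\dot\gamma(0))=0$.
\item[(ii)] There are unit speed geodesics $\gamma_\pm$ with $\gamma_\pm(0)=z$, with $\gamma_+$ escaping, and with $\dot\gamma_+(0)-\dot\gamma_-(0)$ a positive multiple of $\zeta^\sharp$, which have this property: whenever $\gamma_+(s)=\gamma_-(s)\in\B$ and $s\ne0$, the angle between $\dot\gamma_\pm(s)$ is smaller than the angle between $\dot\gamma_\pm(0)$.
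\end{enumerate}
\end{definition}

\begin{example}\label{ex}
\emph{Every non-trapping metric is admissible.} Indeed, (ii) holds whenever the geodesic $\gamma_+$ in the direction $\zeta^\sharp$ escapes. Take $\gamma_-(s)=\gamma_+(-s)$. The initial angle is $\pi$, and a second meeting at angle $\pi$ would make $\gamma_+$ periodic.

For $n\ge3$, many trapping metrics are admissible. In cylindrical coordinates $(\rho,\omega,z'')\in\R_+\times\mathbb S^1\times\R^{n-2}$, every metric
\begin{equation}\label{eq:warp}
d\rho^2+|dz''|^2+w(\rho,z'')^2d\omega^2,\qquad w>0,\quad w-\rho\in C_c^\infty(B_R\cap\{\rho>0\}),
\end{equation}
is admissible, and so are its small perturbations. A strict local maximum of $w$ traps an open set of geodesics. More generally, (ii) is generic among the metrics satisfying (i). See Proposition~\ref{prop:ex}.
\end{example}

\begin{thm}\label{thm:main}
Let $P_1,P_2$ be as in \eqref{eq:P}, and suppose that $g_1(t)$ is admissible for every $t$. Then $S_1=S_2$ if and only if $P_2\mathcal G=\mathcal GP_1$ for a gauge transformation $\mathcal G$. In that case $g_2(t)=\psi_t^*g_1(t)$.
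\end{thm}

\begin{coro}\label{cor:main}
Let $P_j=D_t+\Delta_{g_j(t)}+V_j$ with $V_j$ real. Suppose that each $g_1(t)$ is non-trapping, or more generally admissible. If $S_1=S_2$, then $g_1=g_2$ and $V_1=V_2$.
\end{coro}

Our hypothesis is $S_1=S_2$, whereas \cite{J1} assumes only that $S_1-S_2$ is compact. We use the exact equality in an essential way, and we make no claim about lens rigidity. We also leave open the case of arbitrary trapping: condition (i) fails, for instance, in a cavity behind a narrow neck.

\subsection{Strategy of the proof}

Let $W(t)$ send a solution of $P_1u=0$ at time $t$ to the solution of $P_2u=0$ with the same past. If $S_1=S_2$, then $W(t)$ does not change functions outside $\B$. We must show that it is a gauge transformation. Suppose that this first fails at $t=0$. After a change of gauge, $Q=P_2-P_1$ vanishes for $t\le0$, and $K=W-\Id$ solves $[P_1,K]=-Q$ up to a quadratic error. The main step is Theorem~\ref{thm:linear}, an estimate for this linear equation with the weight $e^{-\lambda t}$, $\lambda\to\infty$. It implies that $Q$ vanishes a little longer.

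The estimate is proved by contradiction, with a defect measure for the coefficients of $Q$. The kernel of $K$ propagates along pairs of geodesics, and its source $Q$ lies on the diagonal. Since $K$ vanishes once the first geodesic has escaped, the contribution of one meeting of the pair must be cancelled by other meetings. Two kinds of pairs exclude this.
\begin{enumerate}
\item \emph{Nearly parallel pairs}, from (i). At a small angle $\vartheta$, the time between meetings has order $\vartheta$, while the meetings lie within $O(\vartheta^2)$ of conjugate points. The weight detects the delay. This forces the measure to be extremely small at spatial frequencies far below $\lambda$.
\item \emph{Pairs at a finite angle}, from (ii). These bound the measure at any frequency by its size at strictly lower frequencies.
\end{enumerate}

\subsection{Literature review}

Hassell and Jia \cite{HJ} proved that $S$ is a Fourier integral operator for non-trapping metrics. Jia \cite{J1} extracted the lens data of $g(t)$ from it and applied the theorem of Stefanov, Uhlmann and Vasy \cite{SUV}. In \cite{J2} he recovered a real potential when the metric is known and admits a convex function. Convexity is a real restriction even for simple metrics, as shown by Amar \cite{Am} and Lam \cite{La}.

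Jia's reduction can be combined with any lens rigidity theorem. Stefanov \cite{St} has recently proved lens rigidity for non-trapping surfaces, and the linearized problem on simple manifolds is solved in \cite{TT}. In dimension $n\ge3$, Stefanov and Uhlmann \cite{SU1} allow trapping when every covector is conormal to a non-trapped geodesic without conjugate points, and prove local lens rigidity near generic metrics. Condition (i) is modelled on theirs. Theorem~\ref{thm:main} is global, needs no genericity, and uses none of these rigidity results.

Time-independent metrics are recovered by the boundary control method of Belishev and Kurylev \cite{BK}. Eskin \cite{E1} extended it to wave equations whose coefficients are analytic in time. Time-dependent lower order terms of Schr\"odinger operators were recovered on flat backgrounds by Eskin \cite{E2} and Caro and Ruiz \cite{CR}, and on a fixed simple manifold by Kian and Tetlow \cite{KT}. Data at two times are also used in \cite[Section~4.3]{E3}.

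Several of our tools are classical. The weight $e^{-\lambda t}$ is that of Carleman's method. Proving an estimate by contradiction with a defect measure follows Lebeau and Burq, see \cite{Bu}. Passing by interpolation from a linear estimate with loss to a nonlinear result follows Stefanov and Uhlmann \cite{SU2}, who apply this to backscattering. From semiclassical analysis we use the Weyl calculus, defect measures, the short time WKB parametrix and Egorov's theorem \cite[Chapters~4, 5, 10, 11]{Zw}. Their estimates are uniform for symbols in bounded sets.

\section{Some preliminaries on pairs of geodesics}\label{sec:pairs}

\subsection{The pair flow}

Fix a metric equal to $g_0$ outside $B_R$. Write $\la\cdot,\cdot\ra$, $|\cdot|$ and $\perp$ for the dual metric on covectors, and set $p(z,\xi)=|\xi|^2$. A geodesic that leaves $\B$ never comes back. Hence the escaping points of $T^*\R^n\setminus0$ form an open set, on which the escape time is locally bounded.

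Let $\varrho=(z,\xi;\zeta,y)\in T^*\R^{2n}$, with $(\zeta,y)$ dual to $(z,\xi)$. For $\theta\in\R$ put
\[
X_\pm=\big(z\mp\tfrac\theta2y,\ \xi\pm\tfrac\theta2\zeta\big),\qquad
\p_\theta=\frac{p(X_+)-p(X_-)}{\theta},\qquad
\p_0=\zeta\cdot\partial_\xi p-y\cdot\partial_zp .
\]
Let $\Phi^\theta_s$ be the Hamilton flow of $\p_\theta$. It moves both $X_+$ and $X_-$ by the geodesic flow $e^{sH_p}$. For $\theta=0$ it moves $(-y,\zeta)$ by the linearized flow, so that $y$ is a Jacobi field. The function $\p_\theta$ is smooth and \emph{even} in $\theta$, and Euler's identity gives $H_{\p_0}(\xi\cdot y)=-\p_0$. Therefore, on compact sets,
\begin{equation}\label{eq:even}
\Phi^\theta_s=\Phi^0_s+O(\theta^2),\qquad H_{\p_\theta}(\xi\cdot y)=-\p_\theta+O(\theta^2).
\end{equation}

A \emph{crossing} is a point $\varrho=(z,\xi;\zeta,0)$ with $\zeta\ne0$. At a crossing,
\begin{equation}\label{eq:cross}
\p_\theta=2\la\xi,\zeta\ra,\qquad \dot y=-2\zeta^\sharp\ne0 .
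\end{equation}
We call it \emph{$\theta$-escaping} if $X_+(\varrho)$ is escaping. Its \emph{returns} are the triples $(s_j,z_j,\zeta_j)$ such that
\[
s_j\neq0,\qquad z_j\in\B,\qquad\Phi^\theta_{s_j}\varrho=(z_j,\xi_j;\zeta_j,0).
\]
The set $\{\zeta=y=0\}$ is invariant, so $\zeta_j\ne0$. By \eqref{eq:cross}, a $\theta$-escaping crossing has finitely many returns.

For $\vartheta>0$ we have $\p_\theta(z,\xi/\vartheta;\zeta,\vartheta y)=\vartheta^{-1}\p_{\vartheta\theta}(z,\xi;\zeta,y)$. This gives a scaling rule:
\begin{equation}\label{eq:scale}
\begin{gathered}
(s_j,z_j,\zeta_j)\text{ is a return of }(z,\xi;\zeta,0)\text{ for }\Phi^{\vartheta\theta}\\
\iff\ (\vartheta s_j,z_j,\zeta_j)\text{ is a return of }(z,\xi/\vartheta;\zeta,0)\text{ for }\Phi^\theta .
\end{gathered}
\end{equation}
In this language, condition (ii) provides a $1$-escaping crossing $(z,\xi;\zeta,0)$ with $\xi\perp\zeta$ whose returns all satisfy $|\zeta_j|<|\zeta|$.

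\subsection{Nearly parallel pairs}

In this subsection we assume condition (i).

\begin{lmm}\label{lem:tau}
Let $\theta\ge0$, $z\in\B$, $\zeta\ne0$ and $\tau\ne0$. There is a $\theta$-escaping crossing $(z,\xi;\zeta,0)$ with $\tau+2\la\xi,\zeta\ra=0$ and without returns.
\end{lmm}

\begin{proof}
Choose an escaping $\xi_0\perp\zeta$ and let $\xi'=\xi_0-\vartheta\tau\zeta/(2|\zeta|^2)$. For small $\vartheta>0$ the crossing $(z,\xi';\zeta,0)$ is $\vartheta\theta$-escaping, with escape time bounded independently of $\vartheta$. Along its trajectory $\p_{\vartheta\theta}=-\vartheta\tau$. By \eqref{eq:even}, $\xi\cdot y=s(\vartheta\tau+O(\vartheta^2))$ up to the escape time. So $y\neq0$ for $s\ne0$ if $\vartheta$ is small. Now apply \eqref{eq:scale}.
\end{proof}

\begin{lmm}\label{lem:max}
Let $\Theta:\{(z,\zeta):z\in\B,\ \zeta\ne0\}\to[-\infty,0]$. Suppose that, for every $1$-escaping crossing $(z,\xi;\zeta,0)$ over $\B$ with $\xi\perp\zeta$,
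\begin{equation}\label{eq:max}
\Theta(z,\zeta)\le\max_j\big(\Theta(z_j,\zeta_j)+s_j\big),
\end{equation}
where the maximum is over its returns and $\max\emptyset=-\infty$. Then $\Theta\equiv-\infty$.
\end{lmm}

\begin{proof}
Suppose $\Theta(z_0,\zeta_0)>-\infty$. Choose an escaping $\xi_0\perp\zeta_0$ and let $\varrho_0=(z_0,\xi_0;\zeta_0,0)$. Choose $s_0$, $L$ and a neighborhood $\mathcal O$ of $e^{-s_0H_p}(z_0,\xi_0)$ so that the trajectories starting in $\mathcal O$ escape and lie over $\B$ only at times in $[1,L]$. Let $\mathcal N$ be a closed ball around $\Phi^0_{-s_0}\varrho_0$ which projects into $\mathcal O$ and misses $\{\zeta=y=0\}$.

For small $\eta>0$ we construct numbers $s_i\in[1,L]$ and crossings $\varrho_i=(z_i,\xi_i;\zeta_i,0)$ over $\B$, with $\xi_i\perp\zeta_i$ and $\Theta_i:=\Theta(z_i,\zeta_i)>-\infty$. Suppose that $\varrho_i^*:=\Phi^0_{-s_i}\varrho_i$ lies in $\mathcal N$, and take the parameter $\vartheta=\eta s_i$. For this parameter $e^{-s_iH_p}X_+(\varrho_i)\in\mathcal O$, so $\varrho_i$ is $\vartheta$-escaping. By \eqref{eq:scale} and \eqref{eq:max} there is a return $\varrho_{i+1}=\Phi^\vartheta_{s_{i+1}-s_i}\varrho_i$ with
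\[
\Theta_i\le\Theta_{i+1}+\eta s_i(s_{i+1}-s_i)
=\Theta_{i+1}+\tfrac\eta2\big(s_{i+1}^2-s_i^2-(s_{i+1}-s_i)^2\big).
\]
Here $s_{i+1}\in[1,L]$ by the choice of $\mathcal O$, and $\xi_{i+1}\perp\zeta_{i+1}$ because $\p_\vartheta$ is conserved. By \eqref{eq:cross} and compactness, $|s_{i+1}-s_i|\ge c>0$.

By \eqref{eq:even}, $\varrho^*_{i+1}=\varrho^*_i+O(\eta^2)$. The construction therefore continues for $I\ge c'\eta^{-2}$ steps. Summing the inequalities and using $\Theta_I\le0$, we get $\Theta_0\le\frac\eta2(L^2-c^2c'\eta^{-2})$. Letting $\eta\to0$ gives a contradiction.
\end{proof}

\subsection{Admissible metrics with trapping}

The next proposition justifies Example~\ref{ex}. It is not used in the proof of Theorem~\ref{thm:main}.

\begin{prop}\label{prop:ex}
\begin{enumerate}
\item[(a)] Admissibility is an open condition in the $C^\infty$ topology.
\item[(b)] Let $\gamma$ be as in \textup{(i)}. If the Jacobi field with $J(0)=0$, $J'(0)=\zeta^\sharp$ has no other zero over $\B$, then \textup{(ii)} holds at $(z,\zeta)$.
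\item[(c)] For $n\ge3$ the metrics \eqref{eq:warp} are admissible.
\item[(d)] For $n\ge3$, a family $g(t)$ satisfying \textup{(i)} for all $t$ is a $C^\infty$ limit of families that are admissible for all $t$.
\end{enumerate}
\end{prop}

\begin{proof}
Return times are locally bounded, and by \eqref{eq:cross} they are locally bounded away from $0$. So when the metric, the crossing and $\theta$ converge, returns can accumulate only at returns of the limit. With the compactness of the cosphere bundle over $\B$, this gives (a). Letting $\theta\to0$ and using \eqref{eq:scale} gives (b).

In (c), the hyperplanes containing the axis $\{\rho=0\}$ are flat and totally geodesic. Every $\zeta$ is conormal to a line in such a hyperplane, which gives (i). The part of $J$ tangent to the hyperplane is linear in $s$, so (b) applies unless $\zeta$ is normal to the hyperplane. In that case take a line parallel to the axis. If it lies in the axis, the metric is flat along it. Otherwise $\partial_\omega$ is a normal Jacobi field without zeros, and Sturm's separation theorem shows that (b) applies.

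For (d), the variable $x=(t,z,\zeta/|\zeta|)$, with $|t|\le T$, ranges over a compact set of dimension $2n$. Fix $x_0$ and choose $l=2n+1$ geometrically distinct geodesics as in (i). Extend them smoothly in $x$ and $g$, and let $J_1,\dots,J_l$ be their Jacobi fields. For each zero $s\ne0$ of $J_i$, pick a point of the $i$th geodesic in $B_R$, between the parameters $0$ and $s$, which is conjugate to neither end and is not an intersection or self-intersection point of these geodesics.

A perturbation of $g$ near that point, vanishing to second order on the geodesic, changes the curvature operator along it by an arbitrary symmetric matrix. Such perturbations move $J_i(s)$ in every normal direction and leave the other $J_{i'}$ unchanged. We thus have a finite dimensional family of perturbations for which the $l(n-1)$ equations $J_1(s_1)=\dots=J_l(s_l)=0$, $s_i\neq0$, are transversal. This persists for $x$ in a fixed neighborhood of $x_0$ and for all metrics near $g$. There are only $2n+l<l(n-1)$ unknowns. By Sard's theorem, almost every small perturbation has no solution, and then (b) applies near $x_0$. By openness, finitely many such steps complete the proof.
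\end{proof}

\section{The intertwining operator and its linearization}

\subsection{The intertwining operator}

Conjugating $P$ by $|g|^{1/4}$ does not change $U(T,-T)$. We do so from now on. Then
\[
P=D_t+a^w,\qquad a=a_2+a_1+a_0,\qquad a_2=\sum g^{jk}\xi_j\xi_k,
\]
where $a^w$ is the Weyl quantization and $a_1$ is real. Throughout, a subscript $j$ on a polynomial in $\xi$ denotes its homogeneous part of degree $j$, and norms of a polynomial are norms of its vector of coefficients.

The operator $a^w$ is elliptic, and it is symmetric up to a smooth bounded function. By the usual energy estimates, $U(t,t')$ and its adjoint are bounded on every $H^l(\R^n)$, locally uniformly in $t,t'$. They act smoothly on $H^\infty=\bigcap_lH^l$.

Given $P_1$ and $P_2$, put $W(t)=U_2(t,-T)U_1(-T,t)$. Then $P_2W=WP_1$.

\begin{lmm}\label{lem:rellich}
If $S_1=S_2$, then $W(t)=\Id$ for $|t|\ge T$, and $\supp(W(t)v-v)\subset\B$ for all $t$ and all $v\in H^\infty$.
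\end{lmm}

\begin{proof}
The first claim is the equality of the propagators. Let $u$ be an $H^\infty$ solution of $P_1u=0$. Then $w=Wu-u$ has compact support in time and solves the free equation for $|z|>R$. Its Fourier transform in time lies in $L^2(\R^n)$ and satisfies $(\Delta_{g_0}+\tau)\hat w(\tau,\cdot)=0$ there. Rellich's theorem states that, for $\tau<0$, an $L^2$ solution of this equation outside a ball vanishes. Since $\hat w$ is entire in $\tau$, we get $w=0$ for $|z|>R$.
\end{proof}

\subsection{The linearized gauge}\label{sub:gauge}

Fix $P$ and let $p=a_2|_{t=0}$. For a polynomial $\ell=\ell_1+\ell_0$ of degree one, let $\mathcal D\ell$ be the Weyl symbol of $i[P,\ell^w]$. It has degree at most two, and
\[
(\mathcal D\ell)_2=\{a_2,\ell_1\},\qquad(\mathcal D\ell)_1=\{a_2,\ell_0\}+\partial_t\ell_1+\{a_1,\ell_1\}.
\]
We regard $B_{R+5}$ as a subset of the torus $\T=\R^n/(2R+12)\mathbb Z^n$, and call $\T\setminus\B$ the \emph{exterior}. There we have $\mathcal D=\partial_t+2\xi\cdot\partial_z$.

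Fix a smooth $\beta\ge0$ on $\T$ with $\beta=0$ on $B_{R+1/2}$ and $\beta=1$ outside $B_{R+1}$. Fix also real cutoffs $\chi\in C_c^\infty(B_{R+2})$ and $\chi_0\in C_c^\infty(B_{R+4})$, with $\chi=1$ on $B_{R+1}$ and $\chi_0=1$ on $B_{R+3}$.

For $j=0,1$, let $d_j=H_p$ act on homogeneous polynomials of degree $j$, and let $d_j^*$ be its adjoint on $L^2(\T)$. The symbol of $d_j$ is multiplication by $2i\la\xi,\zeta\ra$, which is injective for $\zeta\neq0$. A constant or a Killing field that vanishes on an open set is zero. Hence the elliptic operators
\begin{equation}\label{eq:inv}
d_j^*d_j+\beta,\quad j=0,1,\quad\text{are invertible on }\T .
\end{equation}
So are the operators $d_j^*H_{a_2(t)}+\beta$ for small $|t|$.

Let $q$ be a smooth polynomial of degree two, supported in $[0,\delta]\times\B$ with $\delta$ small. Solving first for $\ell_1$ and then for $\ell_0$, we find a unique smooth $\ell$, supported in $[0,\delta]\times\T$, such that
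\begin{equation}\label{eq:gauge}
f:=q-\mathcal D\ell\quad\text{satisfies}\quad d_j^*f_{j+1}=\beta\ell_j,\qquad j=0,1 .
\end{equation}
If $q_2$ and $q_1$ are real, so is $\ell$. On $\R^n$ we use the compactly supported version
\begin{equation}\label{eq:fprime}
f'=q-\mathcal D(\chi\ell)=\chi f-2(\xi\cdot\nabla\chi)\ell .
\end{equation}
Since $\beta=1$ on $\supp\nabla\chi$, the symbol $f'$ is obtained from $f$ by a differential operator of order one in $z$.

\subsection{The weighted estimate}

Fix $\varphi\in C_c^\infty(-2,2)$ with $\varphi=1$ on $[-1,1]$. Let $\Pi_\mu$ be the Fourier projection of $L^2(\T)$ onto $\mu\le(1+\Delta_{g_0})^{1/2}<2\mu$. Let $N\ge5$ be an integer and $\lambda\ge1$. For $t_0\in\R$ and $r\ge\lambda$, we rescale $f$ to the point of view of a wave with speed $r$:
\begin{equation}\label{eq:G}
G^{t_0,r}(\sigma,z,\xi)=r^{-N-1/2}(e^{-\lambda t}f)(t_0+\sigma/r,z,r\xi).
\end{equation}
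Then we define
\[
\|f\|_\lambda=\sup\big\{\|\varphi(D_\sigma/\mu)\Pi_\mu G^{t_0,r}\|_{L^2([0,1]\times\T)}:\ t_0\in\R,\ r\ge\lambda,\ 1\le\mu\le r\big\}.
\]
This is finite for smooth compactly supported $f$.

\begin{lmm}\label{lem:norm}
Let $\|f\|_\lambda\le1$, let $G=G^{t_0,r}$, and let $I$ be a unit interval. For $\mu\ge1$ and $\rho\ge\max(\lambda,\mu)/r$,
\begin{equation}\label{eq:block}
\|\varphi(D_\sigma/\rho\mu)\Pi_\mu G\|_{L^2(I\times\T)}\le2\max(\rho^{N-2},\rho^{N+1}).
\end{equation}
Moreover $\|G\|_{H^{-N-2}(I\times\T)}\le C_N$. Consequently there is $N'$ such that, for all $f$ supported in $[0,1]\times\T$,
\begin{equation}\label{eq:sob}
\|e^{-\lambda t}f\|_{H^{-N-2}(\R\times\T)}\le C\lambda^{N'}\|f\|_\lambda .
\end{equation}
\end{lmm}

\begin{proof}
The definition of the norm at speed $\rho r$ bounds $\varphi(D_\sigma/\rho\mu)\Pi_\mu G_j$ by $\rho^{N-j}$ on every interval of length $1/\rho$. Covering $I$ by such intervals gives \eqref{eq:block}.

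Next decompose $G$ over dyadic $\mu$. For each $\mu$, decompose further by telescoping the cutoffs in \eqref{eq:block} over $\rho=2^i\max(1,\mu/r)$, $i\ge0$. Each piece is $O(\rho^{N+1})$ in $L^2$ on all unit intervals. Its frequency in $(\sigma,z)$ is at least $c\rho\mu$ if $i\geq1$, and is comparable to $\mu\ge\rho$ in $z$ if $i=0$. So the pieces are summable in $H^{-N-2}(I\times\T)$. Taking $r=\lambda$ and undoing the scaling gives \eqref{eq:sob}.
\end{proof}

\begin{thm}\label{thm:linear}
Suppose that $g(0)$ is admissible. There are $N$, $\delta>0$ and $\lambda_0$ with the following property. Let $q$ and $f$ be as in \eqref{eq:gauge}. Let $K(t)$ be a smooth family of operators on $H^\infty$ which vanishes for $t\notin[0,\delta]$ and satisfies $\supp K(t)v\subset\B$ for all $v$. Put $E=[P,K]+q^w$. Then
\[
\|f\|_\lambda\le\sup_te^{-\lambda t}\|E(t)\|_{H^4\to L^2},\qquad\lambda\ge\lambda_0 .
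\]
\end{thm}

We will use that $K'=K+i(\chi\ell)^w$ satisfies
\begin{equation}\label{eq:Kprime}
[P,K']=E-(f')^w,\qquad\supp K'(t)v\subset B_{R+2}.
\end{equation}

\section{The proof of the weighted estimate}

\subsection{Rescaling}

The integer $N$ is fixed in \eqref{eq:N} below, in terms of $g(0)$ only. Suppose the theorem fails for this $N$. Then there is a sequence of data with $\delta\to0$, $\lambda\to\infty$ and
\[
\|f\|_\lambda=1,\qquad\sup_te^{-\lambda t}\|E(t)\|_{H^4\to L^2}\le1 .
\]
We omit the index of the sequence and pass to subsequences freely. Choose $t_0,r,\mu$ so that $G=G^{t_0,r}$ satisfies
\begin{equation}\label{eq:nonzero}
\|\varphi(D_\sigma/\mu)\Pi_\mu G\|_{L^2([0,1]\times\T)}\ge1/2 .
\end{equation}
Put $h=1/r\to0$ and $\ep=1/\mu$. We may assume that
\[
\lambda/r\to\alpha\in[0,1],\qquad\mu/r\to\theta\in[0,1].
\]
By \eqref{eq:nonzero}, Lemma~\ref{lem:norm} and the rapid decay of the kernel of $\varphi(D_\sigma/\mu)$, the support of $G$ stays at a bounded distance from $\sigma=0$. Hence $t_0\to0$. The geometric notions of Section~\ref{sec:pairs} will refer to $g(0)$.

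Let $F,F',\Lambda$ be the functions $f,f',r\ell$, evaluated at $(t_0+h\sigma,z,\xi/h)$ and multiplied by $h^{N+1/2}e^{-\lambda t_0}$. Thus $F=e^{\lambda h\sigma}G$. By \eqref{eq:gauge} and \eqref{eq:fprime},
\begin{equation}\label{eq:rel}
\begin{gathered}
d_j^*F_{j+1}=\beta\Lambda_j,\qquad F'=\chi F-2(\xi\cdot\nabla\chi)\Lambda,\\
F=-(\partial_\sigma+H_p)\Lambda\quad\text{in the exterior}.
\end{gathered}
\end{equation}
After multiplication by $e^{-\lambda h\sigma}$, the functions $F$ and $F'$ are bounded in a fixed negative Sobolev space, uniformly on unit $\sigma$-intervals. The same holds for $\Lambda$ on compact subsets of the exterior. Indeed, the first identity gives this where $\beta=1$, and integrating the last one along outgoing straight lines gives it elsewhere. We refer to these as the \emph{a priori bounds}.

\subsection{An integral identity}

Write $\Op_h$ for the semiclassical Weyl quantization and $\#$ for its product. In the variable $\sigma$ we have
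\[
h^2P=hD_\sigma+\Op_h(a_h),\qquad a_h=h^2a(t_0+h\sigma,z,\xi/h).
\]
Here $a_h\to p$ locally in $C^\infty$, and $\operatorname{Im}a_h=O(h^2)$.

Let $b,b'\in C_c^\infty(\R^{2n})$ be real, with $b$ supported in the set of escaping points. Choose $L$ so that $e^{\sigma H_p}(\supp b)$ lies outside $B_{R+5}$ for $|\sigma|\ge L-1$. Choose $\kappa\in C_c^\infty(-L,L)$ equal to $1$ for $|\sigma|\le L-1$. Finally choose a real $\chi_1\in C_c^\infty(\R^{2n})$ equal to $1$ on a very large ball, which in particular contains the trajectories from $\supp b\cup\supp b'$ for $|\sigma|\le L$.

Conjugation by the propagator of $hD_\sigma+\Op_h(\chi_1a_h)$ acts on Weyl symbols. Denote this action by $\U(\sigma,\sigma')$. It is the propagator of
\begin{equation}\label{eq:moyal}
\partial_\sigma k+\tfrac ih[\chi_1a_h,k]_\#=0 .
\end{equation}
The $L^2$ norm of a symbol is $(2\pi h)^{n/2}$ times the Hilbert--Schmidt norm of its quantization, so $\U$ is uniformly bounded on $L^2(\R^{2n})$.

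For $c$ in a bounded subset of $C_c^\infty$, the map $\frac ih[c,\cdot]_\#$ is uniformly bounded from $H^{l+1}$ to $H^l$, and it converges strongly to $\{c,\cdot\}$. To see this, write $c$ as a Fourier integral and note that for an exponential the map is a difference quotient times that exponential. Differentiating \eqref{eq:moyal} and using Gronwall's inequality, we find that $\U$ and $\U^*$ are uniformly bounded on every $H^l(\R^{2n})$. Each $\sigma$-derivative costs one derivative.

\begin{lmm}\label{lem:identity}
Let $\mathcal I=\int\kappa(\sigma)\,\U(0,\sigma)\big(\chi_1F'(\sigma)\big)\,d\sigma$. Then $b\#\mathcal I\#b'\#b'=O(h)$ in $L^2(\R^{2n})$.
\end{lmm}

\begin{proof}
For unit vectors $u_0,v_0\in L^2$ let
\[
u=U(t,t_0)\Op_h(b')u_0,\qquad v=U(t_0,t)^*\Op_h(b)v_0 .
\]
Then $Pu=0$ and $P^*v=0$. Regard $\kappa$ as a function of $t=t_0+h\sigma$. By Egorov's theorem, $\chi_0(D_t\kappa)v=O(h^\infty)$ in every Sobolev norm. Solve $P^*w_1=\chi_0(D_t\kappa)v$ with $w_1=0$ for $t\ge t_0+Lh$. Then $w_1=O(h^\infty)$ in every $H^l([-1,1]\times\R^n)$.

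The function $w=\kappa v-w_1$ satisfies $P^*w=0$ on $\R\times B_{R+3}$, and $K'u$ has compact support in that set. So \eqref{eq:Kprime} gives the exact identity
\[
\int\big((E-(f')^w)u,w\big)_{L^2}\,dt=0 .
\]
On $\supp w$ we have $e^{\lambda t}\le Ce^{\lambda t_0}$, because $\lambda h$ is bounded. Hence the term containing $E$ is $O(h^{-3}e^{\lambda t_0})$. By \eqref{eq:sob}, the term containing $f'$ and $w_1$ is $O(h^\infty e^{\lambda t_0})$. After rescaling,
\[
\int\kappa\,\big(\Op_h(F')u,v\big)_{L^2}\,d\sigma=O(h^{N-7/2})=O(h).
\]

Replacing $a_h$ by $\chi_1a_h$ changes $u$ and $v$ by $O(h^\infty)$ in every Sobolev norm for $|\sigma|\le L$. Up to errors of the same kind, $u$ and $v$ have bounded semiclassical frequency, so we may also replace $F'$ by $\chi_1F'$. The a priori bounds make all these errors negligible. Thus $\Op_h(b\#\mathcal I\#b')$ has operator norm $O(h)$. Multiply on the right by $\Op_h(b')$ and take Hilbert--Schmidt norms.
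\end{proof}

\subsection{Bounded spatial frequencies}

\begin{lmm}
The sequence $\mu$ tends to infinity.
\end{lmm}

\begin{proof}
Otherwise we may assume that $\mu$ converges and that $\Pi_\mu$ is a fixed projection of finite rank. In this proof $G,F,F',\Lambda$ denote weak limits, with $\Lambda$ defined in the exterior only. They satisfy \eqref{eq:rel}, and $F=e^{\alpha\sigma}G$. The functions in \eqref{eq:nonzero} converge strongly, so \eqref{eq:nonzero} holds in the limit.

Test Lemma~\ref{lem:identity} against a function $w\in C_c^\infty$ supported where $b=b'=1$. The functions $\U(0,\sigma)^*(b\#w\#b'\#b')$ converge to $w\circ e^{-\sigma H_p}$ in every Sobolev norm. Hence $\int F'(\sigma,e^{\sigma H_p}X)\,d\sigma=0$, as a distribution on the set of escaping $X$. Varying the initial point and the speed, we get
\begin{equation}\label{eq:xray}
\sum_{j=0}^2\vartheta^{2-j}\int F_j'(\sigma+\vartheta s,e^{sH_p}X)\,ds=0,\qquad\sigma\in\R,\quad\vartheta>0 .
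\end{equation}

Take $\varphi_1\in C_c^\infty(\{\tau\in\R:\alpha+i\tau\ne0\})$, and apply the convolution operator $e^{\alpha\sigma}\varphi_1(D_\sigma)e^{-\alpha\sigma}$ to $F,F',\Lambda$. It preserves \eqref{eq:rel} and \eqref{eq:xray}, and $\partial_\sigma$ is injective on its range. We keep the notation, and show that now $F=0$.

Let $I_{j,l}=\frac1{l!}\int s^lF'_j(\sigma,e^{sH_p}X)\,ds$, with $I_{j,l}=0$ for $l<0$. The Taylor coefficient of $\vartheta^l$ in \eqref{eq:xray}, together with the injectivity of $\partial_\sigma$, gives
\[
\partial_\sigma^2I_{2,l}+\partial_\sigma I_{1,l-1}+I_{0,l-2}=0,\qquad l\ge0 .
\]
These are the moments in $s$, along the geodesic, of
\[
\mathcal R(F')=\partial_\sigma^2F_2'-\partial_\sigma H_pF_1'+H_p^2F_0' .
\]
This has compact support in $s$, so $\mathcal R(F')=0$ on the escaping set. It is a polynomial in $\xi$, and the escaping set is open and meets every fiber. Hence $\mathcal R(F')=0$ everywhere. In particular $\mathcal R(F)=0$ on $B_{R+1}$. The last identity in \eqref{eq:rel} gives $\mathcal R(F)=0$ in the exterior as well.

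Put $\Lambda'_0=\partial_\sigma F_0$ and $\Lambda'_1=\partial_\sigma F_1-H_pF_0$. Then $\partial_\sigma^2F=(\partial_\sigma+H_p)\Lambda'$ on $\T$, and $\Lambda'=-\partial_\sigma^2\Lambda$ in the exterior. The first identity in \eqref{eq:rel} now gives $(d_1^*d_1+\beta)\Lambda_1'=0$, so $\Lambda'_1=0$ by \eqref{eq:inv}. It then gives $\Lambda_0'=0$ in the same way. Therefore $F=0$.

We have shown that $\varphi_1(D_\sigma)G=0$ for every $\varphi_1$ as above. If $\alpha>0$, then $G=0$. If $\alpha=0$, then $\varphi(D_\sigma/\mu)\Pi_\mu G=\varphi(D_\sigma/\rho\mu)\Pi_\mu G$ for every $\rho>0$, and this tends to zero with $\rho$ by \eqref{eq:block}. Both cases contradict \eqref{eq:nonzero}.
\end{proof}

\subsection{The defect measure}

From now on the semiclassical parameter is $\ep=1/\mu\to0$, and $(\tau,\zeta)$ is dual to $(\sigma,z)$. By Lemma~\ref{lem:norm}, $G$ is microlocally bounded in $L^2$ on compact subsets of $\{\zeta\ne0\}$. Let $\nu$ be its defect measure there, with values in the nonnegative Hermitian matrices. By \eqref{eq:nonzero}, $\nu\ne0$. For a set $\Omega$ in the variables $(\tau,z,\zeta)$, put
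\[
M(\Omega)=\sup_{|I|=1}\operatorname{tr}\nu(I\times\Omega).
\]
By \eqref{eq:block}, this is finite if $\Omega$ is relatively compact in $\{\zeta\neq0\}$.

In the exterior, \eqref{eq:rel} gives
\[
(d_1^*d_1+\beta)\Lambda_1=0,\qquad(d_0^*d_0+\beta)\Lambda_0=-d_0^*\partial_\sigma\Lambda_1 .
\]
This system is elliptic for $\zeta\ne0$. By the a priori bounds, $\Lambda$, $F$ and $F'$ are microlocally $O(\ep^\infty)$ on $\{z\notin\B,\ \zeta\ne0\}$. So $\nu$ is supported over $\B$, and the defect measure of $F'$ is $e^{2\alpha\sigma}\nu$.

Near $\B$ we have $d_j^*G_{j+1}=0$. Hence the density of $\nu$ with respect to $\operatorname{tr}\nu$ has its range in the space $\mathcal V(z,\zeta)$ of polynomials $v$ such that, for $j=0,1$, $v_{j+1}$ is orthogonal to the range of the symbol of $d_j$. We will use the following fact:
\begin{equation}\label{eq:alg}
\text{if $v\in\mathcal V(z,\zeta)$ vanishes on an open piece of $\{\xi:\tau+2\la\xi,\zeta\ra=0\}$, then $v=0$.}
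\end{equation}
Indeed, such a $v$ equals $(\tau+2\la\xi,\zeta\ra)(l_1+l_0)$ with $l_j$ homogeneous of degree $j$. The condition on $v_2$ gives $l_1=0$, and then the condition on $v_1$ gives $l_0=0$.

\begin{prop}\label{prop:transfer}
Let $\varrho=(z_0,\xi_0;\zeta_0,0)$ be a $\theta$-escaping crossing over $\B$, with returns $(s_j,z_j,\zeta_j)$, $1\le j\le J$. Put $\tau_0=-2\la\xi_0,\zeta_0\ra$. Let $\eta>0$, and let $\Omega_j$ be neighborhoods of $(\tau_0,z_j,\zeta_j)$. Then there are a neighborhood $\Omega_0$ of $(\tau_0,z_0,\zeta_0)$ and a constant $C$ such that
\begin{equation}\label{eq:transfer}
M(\Omega_0)\le C\sum_{j=1}^Je^{2\alpha(s_j+\eta)}M(\Omega_j).
\end{equation}
Both $\Omega_0$ and $C$ depend only on $g(0),\theta,\varrho,\eta$ and the $\Omega_j$.
\end{prop}

\begin{proof}
\emph{Step 1: localization at the crossings.} With the parameter $h/\ep$ in the definition of $X_\pm$, we have
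\[
c\#k=\Op_\ep(c\circ X_+)k,\qquad k\#c=\Op_\ep(c\circ X_-)k,
\]
as one checks for exponentials $c$. Thus \eqref{eq:moyal} reads $(\ep D_\sigma+\Op_\ep(\p))k=0$, where
\[
\p=\frac\ep h\big((\chi_1a_h)(X_+)-(\chi_1a_h)(X_-)\big).
\]
All derivatives of $\p$ grow at most linearly in $(\zeta,y)$, uniformly along the sequence, also when $\theta=0$. Locally $\operatorname{Im}\p=O(h^2)=O(\ep^2)$. Choose $b=1$ near $X_+(\varrho)$ and $b'=1$ near $X_-(\varrho)$. Then $\p\to\p_\theta$ in $C^\infty$ near the trajectory $\Phi^\theta_\sigma\varrho$, $|\sigma|\le L$.

Take $\varpi\in C_c^\infty(T^*\R^{2n})$ with small support and $\varpi(\varrho)=1$. For a polynomial-valued function $Y(\sigma,z)$ define
\[
\mathcal TY=\Op_\ep(\varpi)\int\kappa(\sigma)\,\U(0,\sigma)\big(\chi_1Y(\sigma)\big)\,d\sigma .
\]
Lemma~\ref{lem:identity} and the a priori bounds give $\mathcal TF'=O(\ep)$ in $L^2$.

Let $k$ be bounded in $L^2$. By Egorov's theorem and the equation, $\U(0,\sigma)^*\Op_\ep(\varpi)^*k$ is microlocalized near the trajectories from $\supp\varpi$, with $\tau=-\p_\theta$. The error is $O(\ep^\infty)$ in every Sobolev norm, since $\U^*$ is bounded on every $H^l$. To obtain $\mathcal T^*k$, we multiply by $\kappa\chi_1$ and a monomial in $\xi$, and integrate in $\xi$. This integration retains only the points with $y=0$.

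So, by the a priori bounds, only the parts of $F'$ near the finitely many crossings on the trajectory contribute to $\mathcal TF'$. Those outside $\B$ contribute $O(\ep^\infty)$. Put $s_0=0$. For $0\le j\le J$, choose cutoffs $0\le e_j\le1$ with small disjoint supports, equal to $1$ near $(s_j,\tau_0,z_j,\zeta_j)$. We take them supported in $|\sigma-s_j|<\eta/2$, and over $\Omega_j$ when $j\ge1$. If $\supp\varpi$ is small enough, then
\begin{equation}\label{eq:sum}
\sum_{j=0}^J\mathcal T\Op_\ep(e_j)F'=O(\ep).
\end{equation}

\emph{Step 2: the size of each term.} We claim that
\begin{equation}\label{eq:size}
\lim\ep^{-1}\|\mathcal T\Op_\ep(e_j)F'\|_{L^2}^2=\int e_j^2\,e^{2\alpha\sigma}\operatorname{tr}(\mathsf Q\,d\nu),
\end{equation}
where $\mathsf Q=\mathsf Q(\sigma,\tau,z,\zeta)$ is the Hermitian form
\[
\mathsf Q(v)=2\pi\int\big|\varpi\big(\Phi^\theta_{-\sigma}(z,\xi;\zeta,0)\big)\big|^2\,|v(\xi)|^2\,\boldsymbol\delta\big(\tau+2\la\xi,\zeta\ra\big)\,d\xi
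\]
and $\boldsymbol\delta$ is the Dirac distribution.

Let $\sigma,\sigma'$ be close to $s_j$. By Egorov's theorem and the WKB parametrix, the operator $\U(0,\sigma)^*\Op_\ep(\varpi)^*\Op_\ep(\varpi)\U(0,\sigma')$ has, up to a negligible error, the kernel
\[
(2\pi\ep)^{-2n}\int e^{i(\Psi(\sigma,\sigma',z,\xi,\zeta,y)-z'\cdot\zeta-\xi'\cdot y)/\ep}\,c\;d\zeta\,dy .
\]
The amplitude $c$ is supported near $\Phi^\theta_{s_j}\varrho$. At $\sigma=\sigma'$,
\[
\Psi=z\cdot\zeta+\xi\cdot y,\qquad\partial_\sigma\Psi=-\p_\theta+o(1),\qquad c=|\varpi\circ\Phi^\theta_{-\sigma}|^2+o(1).
\]
Near these points $\kappa=\chi_1=1$. To get the kernel of $\mathcal T^*\mathcal T$, multiply by the cutoffs and by monomials in $\xi$ and $\xi'$, and integrate in both variables. Stationary phase in $(\xi',y)$ sets $y=0$ and $\xi'=\partial_y\Psi$, and gives a factor $(2\pi\ep)^n$.

Now write $\Psi|_{y=0}=z\cdot\zeta+(\sigma-\sigma')\tau$. The function $\tau$ so defined is smooth, and it equals $-2\la\xi,\zeta\ra+o(1)$ at $\sigma=\sigma'$. Since $\zeta\ne0$, we may take $\tau$ as one of the $\xi$ variables. The phase becomes $(z-z')\cdot\zeta+(\sigma-\sigma')\tau$. Thus, for $\sigma,\sigma'$ near $s_j$, $\ep^{-1}\mathcal T^*\mathcal T$ is a semiclassical pseudodifferential operator on $\R^{1+n}$ with symbol $\mathsf Q+o(1)$. This proves \eqref{eq:size}.

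\emph{Step 3: conclusion.} By \eqref{eq:alg}, $\mathsf Q$ is positive definite on $\mathcal V$ in a neighborhood $I_0\times\Omega_0$ of $(0,\tau_0,z_0,\zeta_0)$, on which we may assume $e_0=1$. It is bounded on each $\supp e_j$. So \eqref{eq:sum}, \eqref{eq:size} and the triangle inequality give
\[
\int_{I_0\times\Omega_0}e^{2\alpha\sigma}\,d\operatorname{tr}\nu\le C\sum_{j=1}^J\int_{\supp e_j}e^{2\alpha\sigma}\,d\operatorname{tr}\nu .
\]
All choices depended only on the data listed in the statement. Replacing $t_0$ by $t_0+h\sigma_0$ gives the same inequality translated by any $\sigma_0\in\R$. Covering a unit interval by translates of $I_0$ proves \eqref{eq:transfer}.
\end{proof}

\subsection{The vanishing of the measure}

We now show that $\nu=0$, which is the required contradiction.

By Lemma~\ref{lem:tau} and Proposition~\ref{prop:transfer}, $\nu$ is supported in $\{\tau=0\}$. From now on we regard $M$ as a function of sets in the variables $(z,\zeta)$. Apply \eqref{eq:block} at spatial frequencies comparable to $m\mu$, with any $\rho>C(\alpha+\theta m)$. This gives
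\begin{equation}\label{eq:small}
M(\{m\le|\zeta|\le2m\})\le C(\alpha+\theta m)^{2N-4}\qquad\text{for }m>0,\ \theta m\le1 .
\end{equation}
In particular $\nu=0$ if $\alpha=\theta=0$.

For the other cases we rescale once more. Given constants $m,m'>0$, replace $(r,\mu)$ by $(mr,m'\mu)$, and replace $G$ by $G(\sigma/m,z,m\xi)$. Then $(\alpha,\theta)$ becomes $(\alpha/m,\theta m'/m)$. The proofs of Lemma~\ref{lem:identity} and Proposition~\ref{prop:transfer} apply to the new sequence, because the bounds they use change only by constant factors. The constant in \eqref{eq:transfer} does not depend on those bounds.

\smallskip
\emph{Case 1: $\theta=0$ and $\alpha>0$.} Take $m'=1$ and $m\le1$, and let $M^m$ be the analogue of $M$ for the new sequence. A change of variables gives $m^5M\le M^m\le2M$.

Let $Z$ be the set of $(z,\zeta)$ all of whose neighborhoods have $M>0$, and suppose it contains a point. By (i), this point lifts to a $0$-escaping crossing with $\xi\perp\zeta$. Among the crossings on its trajectory that lie over $Z$, take the last one. Apply \eqref{eq:transfer} at that crossing to $M^m$, with $\eta$ and the $\Omega_j$ small. Only returns with $s_j<0$ contribute, so $m^5M(\Omega_0)\le Ce^{-c/m}$ with $c>0$. Letting $m\to0$ gives $M(\Omega_0)=0$, contrary to the definition of $Z$. Hence $Z$ is empty and $\nu=0$.

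\smallskip
\emph{Case 2: $\theta>0$.} After rescaling with $m=1$, $m'=1/\theta$, we may assume $\theta=1$. Now take $m'=m$, and let $M^m$ be the corresponding analogue of $M$. A change of variables gives
\begin{equation}\label{eq:compare}
\rho^5M^m(\rho\Omega)\le M^{\rho m}(\Omega)\le2M^m(\rho\Omega),\qquad0<\rho\le1,
\end{equation}
where dilations act on $\zeta$.

By (ii), every unit covector over $\B$ lifts to a $1$-escaping crossing with $\tau_0=0$ whose returns satisfy $|\zeta_j|<1$. Apply Proposition~\ref{prop:transfer} with the $\Omega_j$ relatively compact in $\{0<|\zeta|<1\}$, and select a finite cover of the unit covectors by the sets $\Omega_0$. If $\gamma\in(\frac12,1)$ is close to $1$, these sets cover
\[
\Sigma=\{z\in\B,\ \gamma\le|\zeta|\le1\},
\]
and the sets $\Omega_j$ lie in $\{\gamma^{J_0+1}\le|\zeta|\le\gamma\}$ for some $J_0$. Put $\mathcal M(m)=M^m(\Sigma)$. By \eqref{eq:transfer} and \eqref{eq:compare},
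\begin{equation}\label{eq:descent}
\mathcal M(m)\le C_0e^{C_0\alpha/m}\max_{1\le j\le J_0}\mathcal M(\gamma^jm),\qquad m>0 .
\end{equation}
The constants $C_0,\gamma,J_0$ depend only on $g(0)$. We fix $N\ge5$ so that
\begin{equation}\label{eq:N}
C_0\gamma^{2N-4}<1 .
\end{equation}
It suffices to prove that $\mathcal M(m)=0$ for all $m>0$.

If $\alpha=0$, then \eqref{eq:small} and \eqref{eq:compare} give $\mathcal M(m)\le Cm^{2N-4}$ for $m\le1$. Iterating \eqref{eq:descent} $i$ times yields $\mathcal M(m)\le CC_0^i(\gamma^im)^{2N-4}$ for large $i$. This tends to zero by \eqref{eq:N}.

If $\alpha>0$, define
\[
\Theta(z,\zeta)=\inf_\Omega\ \limsup_{m\to0}\frac m{2\alpha}\log M^m(\Omega),
\]
where $\Omega$ runs over the neighborhoods of $(z,\zeta)$. By \eqref{eq:small} and \eqref{eq:compare}, $\Theta\le0$. Apply \eqref{eq:transfer} to $M^m$, whose parameter is $\alpha/m$, and let $m\to0$. Then shrink $\eta$ and the $\Omega_j$. The result is \eqref{eq:max}, so $\Theta\equiv-\infty$ by Lemma~\ref{lem:max}. Since $\Sigma$ is compact,
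\[
e^{C/m}\mathcal M(m)\to0\quad\text{as }m\to0,\quad\text{for every }C.
\]
Starting from any $m_0$, iterate \eqref{eq:descent} along maximizers $m_{i+1}\le\gamma m_i$. Both $i$ and $\sum_{l<i}1/m_l$ are $O(1/m_i)$. Hence $\mathcal M(m_0)\le e^{C/m_i}\mathcal M(m_i)\to0$.

\smallskip
Thus $\nu=0$ in every case, and Theorem~\ref{thm:linear} is proved. \qed

\section{Determining the operator}

Assume that $S_1=S_2$ and that each $g_1(t)$ is admissible. Say that $W(t)$ is \emph{pointwise} if
\[
W(t)v=e^{i\phi}(\det d\psi)^{1/2}\,v\circ\psi,
\]
with $\psi$ a diffeomorphism, $\phi$ real, and $\psi=\Id$, $e^{i\phi}=1$ outside $\B$. This holds for $t\le-T$. We show that it holds for all $t$. Suppose not, and translate time so that $0$ is the infimum of the times at which it fails.

\subsection{Normalizing the gauge}

Define the smooth functions
\[
w_0=1+(W-\Id)\chi_0,\qquad w_j=z_j+(W-\Id)(z_j\chi_0),\quad1\le j\le n .
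\]
When $W(t)$ is pointwise,
\begin{equation}\label{eq:read}
w_0=e^{i\phi}(\det d\psi)^{1/2},\qquad w_j=w_0\psi_j .
\end{equation}
In that case $W^{-1}\chi_0=(1/w_0)\circ\psi^{-1}$ on $\B$. Since $W^{-1}$ is uniformly bounded on Sobolev spaces, $|w_0|\ge c>0$ for $t<0$.

By continuity there is $\delta_0>0$ such that, for $t\le\delta_0$, we have $w_0\ne0$ and the map $\psi_j:=\operatorname{Re}(w_j/w_0)$ has positive Jacobian. By Lemma~\ref{lem:rellich} this map is the identity outside $\B$. It is therefore a proper local diffeomorphism of $\R^n$, hence a diffeomorphism. Define the unitary operators
\[
\mathcal G(t)v=\frac{w_0}{|w_0|}(\det d\psi)^{1/2}\,v\circ\psi,\qquad t\le\delta_0,
\]
and put
\[
P=P_1,\qquad K=\mathcal G^{-1}W-\Id,\qquad q^w=\mathcal G^{-1}P_2\mathcal G-P .
\]
Then $K$ and $q$ vanish for $t\le0$, and both $q$ and the functions $Kv$ are supported in $\B$. The parts $q_2,q_1$ are real, because $\mathcal G$ is unitary. The relation $P_2W=WP_1$ becomes
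\begin{equation}\label{eq:K}
[P,K]+q^w=-q^wK .
\end{equation}
Finally, the choice of $\mathcal G$ gives
\begin{equation}\label{eq:normal}
\operatorname{Im}(K\chi_0)=0,\qquad\operatorname{Re}([K,z_j]\chi_0)=0 .
\end{equation}
Indeed, on $\B$ the function $(\Id+K)\chi_0$ is positive. The quotient of $(\Id+K)(z_j\chi_0)$ by it is $(w_j/w_0)\circ\psi^{-1}$, whose real part is $z_j$.

\subsection{Continuation in time}

\begin{prop}\label{prop:continue}
Both $q$ and $K$ vanish for small $t>0$.
\end{prop}

\begin{proof}
Let $|\cdot|_{l,t}$ be the $C^l$ norm on $(-\infty,t]\times\T$, and put $\mathsf e(t)=|q|_{0,t}$. Then $\mathsf e(t)=O(t^\infty)$ as $t\downarrow0$. We use the following interpolation inequality for a fixed smooth $w$ that vanishes for $t\le0$. For all $l,l'$ and $0<\eta<1$,
\begin{equation}\label{eq:interp}
|w|_{l,t}\le C\|w\|^{1-\eta}_{H^{-l'}((-\infty,t)\times\T)} .
\end{equation}
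The constant involves a high norm of $w$, and is independent of $t\le\delta_0$.

Duhamel's formula for \eqref{eq:K} reads
\[
K(t)=-i\int_0^t\widetilde U(t,t')\,q^w(t')\,U(t',t)\,dt',
\]
where $U$ and $\widetilde U$ are the propagators of $P$ and $P+q^w$. With \eqref{eq:interp}, this gives for every $l$
\begin{equation}\label{eq:quad}
\|q^wK(t)\|_{H^{l+4}\to H^l}\le C_l\,\mathsf e(t)^{7/4}.
\end{equation}

Take $\delta\le\delta_0$ as in Theorem~\ref{thm:linear}. Multiply $q$ and $K$ by a cutoff in time which equals $1$ for $t\le\delta/2$ and vanishes for $t\ge\delta$. Let $f,f',\ell,K',E$ be associated with these data. Then $\ell$ is real, $E=-q^wK$ for $t\le\delta/2$, and $E(t):H^4\to L^2$ is uniformly bounded.

We first bound $q$ by $f$. Write $\chi\ell=Y\cdot\xi+Y_0$. Then $K=K'-Y\cdot\nabla-\frac12\operatorname{div}Y-iY_0$, so \eqref{eq:normal} gives
\[
Y_0=\operatorname{Im}(K'\chi_0),\qquad Y_j=\operatorname{Re}([K',z_j]\chi_0).
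\]
By \eqref{eq:Kprime},
\[
K'(t)=i\int_0^tU(t,t')\big(E-(f')^w\big)(t')\,U(t',t)\,dt' .
\]
These formulas bound $\chi\ell$, its spatial derivatives and its first time derivative in terms of $E$ and $f'$. Since $q=f'+\mathcal D(\chi\ell)$, we obtain from \eqref{eq:quad} that $\mathsf e(t)\le C|f|_{l,t}+C\mathsf e(t)^{7/4}$ for some $l$. The last term is absorbed on an interval $[0,\delta_1]$ with $0<\delta_1\le\delta/2$.

On that interval, \eqref{eq:interp}, \eqref{eq:sob} and Theorem~\ref{thm:linear} give, for some $N''$ and all $\lambda\ge\lambda_0$,
\[
\mathsf e(t)^{7/6}\le C\lambda^{N''}e^{\lambda t}\|f\|_\lambda
\le C\lambda^{N''}e^{\lambda t}\Big(\sup_{0\le t'\le\delta_1}e^{-\lambda t'}\mathsf e(t')^{7/4}+e^{-\lambda\delta_1}\Big).
\]
Define
\[
Z(\lambda)=C_1\lambda^{2N''}\Big(\sup_{0\le t\le\delta_1}e^{-\lambda t}\mathsf e(t)^{7/6}+e^{-\lambda\delta_1}\Big).
\]
If $C_1\ge1$ is large, the preceding inequality at $3\lambda/2$ implies
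\[
Z(3\lambda/2)\le Z(\lambda)^{3/2},\qquad\lambda\ge\lambda_0 .
\]
Since $\mathsf e(t)=O(t^\infty)$, we have $Z(\lambda)\to0$. Choose $\lambda_1\ge\lambda_0$ with $Z(\lambda_1)\le e^{-1}$. Along the sequence $\lambda=(3/2)^i\lambda_1$ we then have $Z(\lambda)\le e^{-\lambda/\lambda_1}$, and so $\mathsf e(t)^{7/6}\le e^{\lambda(t-1/\lambda_1)}$. Hence $q=0$ for $t<\min(\delta_1,1/\lambda_1)$. Duhamel's formula gives $K=0$ there too.
\end{proof}

\subsection{The proof of the main theorem}

By Proposition~\ref{prop:continue}, $W=\mathcal G$ is pointwise up to some positive time. This contradicts the choice of the origin of time. So $W(t)$ is pointwise for every $t$.

By \eqref{eq:read}, $\psi$ and $e^{i\phi}$ are smooth on $\R^{1+n}$. By Lemma~\ref{lem:rellich} they are trivial outside $[-T,T]\times\B$. The complement of this set is connected, so we can choose a smooth $\phi$ that vanishes there. Comparing the second order terms in $P_2W=WP_1$ gives $g_2(t)=\psi_t^*g_1(t)$. Undoing the conjugations by $|g_j|^{1/4}$ therefore cancels the factor $(\det d\psi)^{1/2}$, and $W$ becomes a gauge transformation.

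Conversely, a gauge transformation with $P_2\mathcal G=\mathcal GP_1$ maps solutions to solutions and does not change them for $|t|\ge T$. So $S_1=S_2$. This proves Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Applying $P_2\mathcal G=\mathcal GP_1$ to the constant function $1$ gives
\[
\partial_t\phi+|d_z\phi|^2_{g_2}+i\Delta_{g_2}\phi+V_2=\psi_t^*V_1 .
\]
The imaginary part shows that $\phi(t,\cdot)$ is harmonic. It has compact support, so $\phi=0$ and $V_2=\psi_t^*V_1$. Since also $g_2=\psi_t^*g_1$, the intertwining relation reduces to $\partial_t\psi_t=0$. Hence $\psi_t=\Id$.
\end{proof}

\appendix

\section{The forward problem for a pull-back}

Corollary~\ref{cor:main} shows that a time-dependent pull-back of the metric changes $S$. The standard high velocity computation below shows that the change need not even be compact. So the `if' direction of \cite[Theorem~1.1]{J1} needs a further condition on $\psi$. The `only if' direction, which is the main goal of that paper, is not affected.

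\begin{prop}
Let $P_j=D_t+\Delta_{g_j(t)}$, with $g_1=g_0$ and $g_2(t)=\psi_t^*g_0$. Put $Y=(\partial_t\psi_t)\circ\psi_t^{-1}$. If $S_2-S_1$ is compact on $L^2$, then $Y(t,\cdot)$ is a gradient for every $t$.
\end{prop}

\begin{proof}
The function $v\circ\psi$ is annihilated by $P_2$ exactly when $(P_1+Y\cdot D_z)v=0$. Fix $t_0$, a unit vector $\omega$ and $c\in C_c^\infty(\R^n)$. For $|t-t_0|\le C/r$, the function
\[
v_r=e^{i(r\omega\cdot z-r^2t)}\,c\big(z-2r(t-t_0)\omega\big)\exp\Big(-\frac i2\int_{-\infty}^0\omega\cdot Y(t_0,z+s\omega)\,ds\Big)
\]
solves this equation with an error $O(1)$ in $L^2$. Take $C$ large, and extend $v_r$ to other times by the free evolution. For those times it is $O(r^{-\infty})$ on $B_R$, with all derivatives. By Duhamel's formula, $v_r$ is within $O(1/r)$ of a true solution on $[-T,T]$.

As $r\to\infty$, $v_r(-T)$ tends weakly to zero, while
\[
\|(U_2-U_1)(T,-T)v_r(-T)\|_{L^2}\to\|(e^{-iI/2}-1)c\|_{L^2},\qquad I(z)=\int_\R\omega\cdot Y(t_0,z+s\omega)\,ds .
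\]
Compactness forces $e^{-iI/2}=1$. Since $I$ is continuous and vanishes on distant lines, $I=0$ for every $\omega$. By the Fourier slice theorem, $Y(t_0,\cdot)$ is a gradient.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Am} S. Amar, \emph{A simple manifold with no convex foliation in three dimensions and above}, arXiv:2611.39351.

\bibitem{BK} M. Belishev and Y. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations 17 (1992).

\bibitem{Bu} N. Burq, \emph{Semi-classical estimates for the resolvent in nontrapping geometries}, Int. Math. Res. Not. (2002).

\bibitem{CR} P. Caro and A. Ruiz, \emph{An inverse problem for data-driven prediction in quantum mechanics}, J. Math. Phys. 65 (2024).

\bibitem{E1} G. Eskin, \emph{Inverse hyperbolic problems with time-dependent coefficients}, arXiv:math/0508161.

\bibitem{E2} G. Eskin, \emph{Inverse problems for the Schr\"odinger equations with time-dependent electromagnetic potentials and the Aharonov--Bohm effect}, arXiv:math/0611342.

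\bibitem{E3} G. Eskin, \emph{Aharonov--Bohm effect revisited}, arXiv:1504.04784.

\bibitem{HJ} A. Hassell and Q. Jia, \emph{The scattering map for the Schr\"odinger operator on curved spaces}, arXiv:2601.20225.

\bibitem{J1} Q. Jia, \emph{Determining metrics from the scattering map of the time-dependent Schr\"odinger equation}, arXiv:2604.20160.

\bibitem{J2} Q. Jia, \emph{Determining potentials from the scattering map of the time-dependent Schr\"odinger equation}, arXiv:2606.26581.

\bibitem{KT} Y. Kian and A. Tetlow, \emph{H\"older-stable recovery of time-dependent electromagnetic potentials appearing in a dynamical anisotropic Schr\"odinger equation}, Inverse Probl. Imaging 14 (2020).

\bibitem{La} K. Lam, \emph{Simple manifolds need not admit strictly convex foliations}, arXiv:2611.39358.

\bibitem{St} P. Stefanov, \emph{Local and global lens rigidity and tensor tomography on Riemannian surfaces}, arXiv:2612.40316.

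\bibitem{SU1} P. Stefanov and G. Uhlmann, \emph{Local lens rigidity with incomplete data for a class of non-simple Riemannian manifolds}, J. Differential Geom. 82 (2009).

\bibitem{SU2} P. Stefanov and G. Uhlmann, \emph{Linearizing non-linear inverse problems and an application to inverse backscattering}, J. Funct. Anal. 256 (2009).

\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy, \emph{Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge}, Ann. of Math. 194 (2021).

\bibitem{TT} \emph{Tensor tomography from two local theorems}, preprint, arXiv:2612.35865.

\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
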